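\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\pd}{\partial}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\x}{\mathbf{x}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SL}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\title{Nonconvex scattering in flatland: \\ Almost frequency-independent solutions via chirps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of acoustic scattering by a smooth, sound-soft obstacle in two dimensions at large wave number $k$. The obstacle is nontrapping and its curvature vanishes only to finite order, but it need not be convex. We prove that, on any compact set of incoming directions that avoids a finite exceptional set, the solution can be computed to accuracy $\eps$ in $O((k/\eps)^\delta)$ operations, for every $\delta>0$. The count includes all setup and quadrature, and one computation serves all these directions at once. Multiple reflections, caustics and shadow boundaries are allowed. The bistatic radar cross section is obtained at the same cost away from finitely many \emph{pairs} of directions.

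The solution is represented as a short sum of chirps with semialgebraic amplitudes and phases. For this representation the exceptional set cannot be removed: a plane wave that enters a whispering gallery through an inflection point requires at least $k^c$ chirps, for some $c>0$.
\end{abstract}

%-----------------------------------------------------------------------
\section{Introduction}

Let $D\subset\R^2$ be an obstacle bounded by a smooth simple closed curve $\Gamma$. Let $\Omega$ be its exterior and $\nu$ the unit normal pointing into $\Omega$. A plane wave $u^{inc}=e^{ik\omega\cdot x}$, with $k\ge1$ and $\omega\in S^1$, produces a total field $u(x,\omega)$ such that
\[
(\Delta+k^2)u=0 \ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma,\qquad u-u^{inc}\ \text{ is outgoing}.
\]
Put $G(x)=\frac i4H_0^{(1)}(k|x|)$ and $\SL\psi(x)=\int_\Gamma G(x-y)\psi(y)\,dy$. Then $u=u^{inc}-\SL\psi$, where the surface current $\psi=\pd_\nu u$ solves
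\begin{equation}\label{eq:bie}
A\psi(x):=\frac12\psi(x)+\int_\Gamma(\pd_{\nu_x}-ik)G(x-y)\,\psi(y)\,dy=(\pd_\nu-ik)u^{inc}(x),\qquad x\in\Gamma .
\end{equation}
The radar cross section in the direction $\theta\in S^1$ is $|F|^2/4k$, where
\[
F(\theta,\omega)=\int_\Gamma e^{-ik\theta\cdot y}\psi(y,\omega)\,dy .
\]

Demanet and Ying \cite{DY} proved that the single and double layer kernels have $O(k^{1+\delta})$ significant coefficients in a frame of wave atoms. Their intended application was the radar cross section, for which the equation must be solved for all $\omega$. With about $k$ unknowns for each of about $k$ directions, this still takes at least $k^2$ operations.

Geometrical optics suggests that the work should hardly depend on $k$. For convex obstacles this idea has led to a well developed theory, recalled in Section \ref{sec:related}. A nonconvex obstacle raises three difficulties. Waves are reflected several times. Their caustics and shadow boundaries fall on the obstacle itself. Finally, rays can be captured by a concave arc and follow it as a whispering gallery.

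We show that only the third difficulty is an obstruction, and that it concerns finitely many directions. The method rests on two facts.
\begin{itemize}
\item For every other direction, $\psi$ is a finite sum of oscillatory integrals of bounded dimension. Their phases are \emph{universal}: they contain no information about rays. Their amplitudes are unknown, but lie close to a small explicit space. We can therefore find $\psi$ by least squares, without tracing a ray or evaluating a diffraction coefficient.
\item Such integrals can be computed in $O(k^\delta)$ operations, as functions of their parameters, however degenerate their stationary points are.
\end{itemize}

\subsection{Chirp sums}

We describe $\Gamma$ by a smooth regular $1$-periodic parametrization $\x(s)$, and $S^1$ by the angle. Functions on products of $\Gamma$, $S^1$ and intervals then become functions on a cube $[0,1]^d$.

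A function is \emph{semialgebraic} if its graph is described by finitely many polynomial equations and inequalities, which we take to have rational coefficients. A \emph{template} is a pair of semialgebraic functions $a(x,\lambda)\in\mathbb{C}$ and $\phi(x,\lambda)\in\R$ on $[0,1]^d\times\R^q$. A \emph{chirp sum} with this template is a function
\[
\sum_{j=1}^K a(x,\lambda_j)\,e^{i\phi(x,\lambda_j)},
\]
stored as the list $\lambda_1,\dots,\lambda_K$. It is \emph{$B$-bounded} if all its amplitudes and phases are at most $B$ in modulus. A basic example has polynomial phases of fixed degree, and polynomial amplitudes of fixed degree restricted to boxes. Templates never depend on $k$ or $\eps$.

An \emph{operation} is an arithmetic operation, a comparison, or the evaluation of an elementary function or of a derivative $\x^{(l)}(s)$, on real numbers. We call a smooth function \emph{explicit} if each of its derivatives can be evaluated in a bounded number of operations. By the Tarski--Seidenberg theorem, an inequality such as $\phi(x,\lambda)<t$ is decided in a bounded number of operations. Bisection therefore evaluates a $B$-bounded chirp sum at a point, to accuracy $\eps$, in $O(K\log(2KB/\eps))$ operations.

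\subsection{Rays}\label{sec:rays}

We make two hypotheses throughout.
\begin{itemize}
\item[(H1)] The curvature of $\Gamma$ vanishes only to finite order. Its finitely many zeros are called \emph{flat points}.
\item[(H2)] $D$ is nontrapping: the generalized rays of Melrose and Sj\"ostrand \cite{MS} leave each bounded set in a uniformly bounded time.
\end{itemize}
The first holds for all analytic curves and for an open dense set of smooth ones. The second holds, for instance, for strictly star-shaped obstacles. Thus kites and stars like those of \cite{DY} are included.

Under (H1), a generalized ray is determined by any one of its points and directions, and depends continuously on them. In bounded time it consists of finitely many segments and arcs of $\Gamma$; see \cite{MS} and \cite[\S24.3]{Hor}. It is reflected at a transversal contact and goes straight through a tangential contact at a strictly convex point. It can join $\Gamma$ only at a flat point.

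A ray is \emph{singular} if it is tangent to $\Gamma$ at a flat point. There are at most two singular rays per flat point. The $i$-th one comes from infinity with a direction $\omega_i$ and leaves with a direction $\theta_i$. The \emph{exceptional set} is
\[
E=\{\omega_i\}.
\]
We call $(x,\theta)\in\Omega\times S^1$ \emph{regular} if its forward ray is never tangent to $\Gamma$ at a flat point. This ray has finitely many contacts, each transversal or tangential at a strictly convex point.

\subsection{Complexity of the scattering problem}

Our main result is the following.

\begin{theorem}\label{teo:main}
Assume (H1) and (H2). Let $W\subset S^1\setminus E$ be compact and let $\delta>0$. There exist a template, a constant $C$ and an algorithm with the following property. Given $k\ge1$ and $0<\eps\le1$, the algorithm produces, in at most
\[
C\,(k/\eps)^\delta
\]
operations, a $C(k/\eps)^C$-bounded chirp sum $\tilde\psi$ such that
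\[
|\psi(y,\omega)-\tilde\psi(y,\omega)|\le\eps\qquad\text{for all }y\in\Gamma,\ \omega\in W .
\]
The same holds for $F(\theta,\omega)$ with $\theta\in S^1$, and for $u(x,\omega)$ with $x$ in any fixed bounded subset of $\Omega$.
\end{theorem}

The error is absolute and pointwise, so it is controlled in the shadows and on the caustics as well. Taking $\eps=k^{-N}$ shows that any polynomial accuracy costs less than any power of $k$.

For the far field, even the exceptional directions can be treated, unless the observer looks along the corresponding outgoing ray.

\begin{corollary}\label{teo:cor}
The statement about $F$ holds on every compact subset of $S^1\times S^1$ that contains none of the pairs $(\theta_i,\omega_i)$. In particular, if $\theta_i\ne-\omega_i$ for all $i$, the monostatic amplitude $F(-\omega,\omega)$ is obtained for all $\omega\in S^1$ in $O((k/\eps)^\delta)$ operations.
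\end{corollary}

For the current, on the other hand, the restriction on $W$ is needed.

\begin{theorem}\label{teo:lower}
Suppose that a singular ray, of incoming direction $\omega$, has its first contact with $\Gamma$ at a simple zero of the curvature. There exists $c>0$ such that, for every template, every $C$ and all large $k$, a $k^C$-bounded chirp sum $\tilde\psi$ with $\sup_\Gamma|\psi(\cdot,\omega)-\tilde\psi|\le1$ has at least $k^c$ terms.
\end{theorem}

The hypothesis holds, for example, for the polar curve $r=1+a\cos2t$ with $a$ slightly larger than $1/5$.

These are complexity statements. We do not estimate the constants, which depend on $D$, $W$ and $\delta$, and we do not claim that the algorithm is practical. Trapping obstacles are not covered. Theorem \ref{teo:lower} concerns chirp sums rather than all algorithms, and we do not know the best exponent $c$.

Theorem \ref{teo:main} and Corollary \ref{teo:cor} are proved in Section \ref{sec:analysis}, and Theorem \ref{teo:lower} in Section \ref{sec:lower}. The technical lemmas are proved in the Appendix.

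\subsection{Related work}\label{sec:related}

Wave atom expansions \cite{DY} and multipole or directional methods \cite{Rok,EY} apply the integral operator in nearly $k$ operations for general shapes. Butterfly solvers are observed to compress its inverse to nearly $k$ numbers \cite{LGM}; see \cite{MO} for the status of direct solvers at high frequency. All these methods resolve the wavelength.

Hybrid numerical-asymptotic methods, surveyed in \cite{CGLS}, build the oscillations into the trial space. Bruno, Geuzaine, Monro and Reitich \cite{BGMR} observed frequency-independent running times for smooth convex obstacles. For such obstacles, Dom\'inguez, Graham and Smyshlyaev \cite{DGS} proved that about $k^{1/9}$ unknowns suffice. Ecevit and \"Ozen \cite{EO} and Ecevit and Eruslu \cite{EE} reduced this to $O(k^\delta)$. These are the results closest to Theorem \ref{teo:main}. Beyond convexity, Ecevit and Reitich \cite{ER} analyzed multiple scattering between convex bodies under visibility conditions, and Chandler-Wilde, Hewett, Langdon and Twigger \cite{CHLT} treated a class of nonconvex polygons. We know of no earlier sublinear bound for plane wave scattering by general smooth nonconvex obstacles.

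Several of our tools are borrowed. The description of a grazing wave is that of Melrose and Taylor \cite{MT}, and joining local solutions along a ray is a classical microlocal device. The integration lemma combines Filon quadrature \cite{IN} with a derivative bound from the work of Yomdin and Gromov \cite{Yom}. Tame geometry has been applied to the structure and size of oscillatory integrals in \cite{CCMRS,BGZZ}, and \cite{GHH} gives a numerical method for polynomial phases in one variable. Regularized least squares in redundant systems is studied in \cite{AH}. The lower bound uses Lazutkin's coordinates \cite{Laz} and Gaussian beams \cite{Ral}. The study of whispering galleries at an inflection goes back to Popov \cite{Pop}.

%-----------------------------------------------------------------------
\section{Complexity analysis}\label{sec:analysis}

We first set up a calculus of chirp sums. We then write $\psi$ as a sum of integrals to which the calculus applies, and determine the unknown amplitudes from (\ref{eq:bie}).

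\subsection{Integration of chirp sums}

Let $M\ge\max(k,2)$ be a large parameter; in the end it will be a fixed multiple of $k/\eps$. Consider a family of functions $f$ on $[0,1]^d$, indexed by $k$, $M$ and possibly other data, with $|f|=O(M^C)$. We call it \emph{compressible} if for all $N,\delta>0$ there are a template, a constant $C'$ and an algorithm that computes from the index, in $O(M^\delta)$ operations, an $M^{C'}$-bounded chirp sum within $O(M^{-N})$ of $f$ at every point. For $d=0$ this means that a number can be computed to accuracy $O(M^{-N})$ at that cost.

\begin{lemma}\label{teo:deriv}
Let $g(t,\lambda)$ be semialgebraic, defined for $t$ in a bounded interval, and let $r\ge1$. For each $\lambda$ the interval splits into a bounded number of points and open intervals $I$, with endpoints semialgebraic in $\lambda$, on which $g$ is $C^r$ in $t$ and
\[
|\pd_t^lg|\le C_r\operatorname{dist}(t,\pd I)^{-l}\sup_I|g|,\qquad 0\le l\le r .
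\]
\end{lemma}

\begin{lemma}\label{teo:int}
If $f(x,y)$ is compressible on $[0,1]^d\times[0,1]$, then $\int_0^1f(x,y)\,dy$ is compressible.
\end{lemma}

\begin{lemma}\label{teo:rules}
\begin{itemize}
\item[(a)] Sums, products and conjugates of compressible families are compressible.
\item[(b)] If $f$ is explicit, it is compressible, and so is $e^{ikf}$ when $f$ is real.
\item[(c)] If $f$ is compressible on a box, with Lipschitz constant $O(M^C)$, and $X$ is an explicit map into that box, then $f\circ X$ is compressible.
\item[(d)] If $f$ is compressible on $\Gamma$, so are $Af$ and, on any square, $\SL f$. If $f$ is compressible on a square and vanishes in a fixed neighborhood of $\Gamma$, then the Cauchy data of $G*f$ on $\Gamma$ are compressible. In both cases $f$ may depend on further variables.
\end{itemize}
\end{lemma}

\subsection{Wave packets: preliminaries}\label{sec:prelim}

Functions now depend on $k$. One is \emph{negligible} if all its derivatives are $O(k^{-\infty})$ on bounded sets, up to the boundary if there is one. We write $f\equiv g$ if $f-g$ is negligible. We denote by $\WF$ the semiclassical wavefront set with small parameter $1/k$ \cite{Zw}.

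A \emph{packet} in an open set $U\subset\R^2\times\R^2$ is a smooth function $f$, supported in a fixed compact subset of $\Omega$ and polynomially bounded in $k$, such that $f\equiv b(x,-i\nabla/k)f$ for some $b\in C_c^\infty(U)$. After a negligible change, its support lies in the projection of $U$.

Let $P=\Delta+k^2$. Let $Rf$ be the outgoing solution of $-Pw=f$ in $\Omega$ with $w=0$ on $\Gamma$. Put $R^+f=G*f$ and $R^-f=\overline G*f$. For a function on the plane or on $\Gamma$, set
\[
\F f(\theta)=\frac i{4\pi}\int e^{-ik\theta\cdot x}f(x)\,dx .
\]
Since $G-\overline G=\frac i2J_0(k|x|)$, we have
\begin{equation}\label{eq:herglotz}
R^+f-R^-f=\int_{S^1}e^{ik\theta\cdot x}\F f(\theta)\,d\theta .
\end{equation}
For an amplitude $V(y,\theta)$ on $\Gamma\times S^1$, depending on $k$, define
\[
T_Vc(y)=\int_{S^1}V(y,\theta)\,e^{ik\theta\cdot y}c(\theta)\,d\theta .
\]
We call $V$ \emph{admissible} if $|\pd^\alpha V|\le C_\alpha k^{1+|\alpha|/3}$ and if, for every $N$,
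\begin{equation}\label{eq:adm}
V=V^\sharp(y,\theta,\nu(y)\cdot\theta)+O(k^{-N}),\qquad
|\pd_{y,\theta}^\alpha\pd_z^lV^\sharp(y,\theta,z)|\le C_{\alpha l}\,k\,(k^{-1/3}+|z|)^{-l},
\end{equation}
for some $V^\sharp$ on $\Gamma\times S^1\times[-1,1]$.

We will use the following known facts.
\begin{itemize}
\item[(F1)] \emph{Stability.} Under (H2), the cutoff resolvent $R$ has $L^2$ norm $O(1/k)$, and $\|A^{-1}\|_{L^2\to L^2}=O(1)$ for $k\ge1$; see \cite[\S1 and Theorem 1.13]{BSW}. By elliptic regularity, an outgoing $w$ is negligible if $w|_\Gamma$ is negligible and $Pw$ is negligible with fixed compact support.

\item[(F2)] \emph{Free propagation.} Let $f$ be a packet. Away from its support, $\WF(R^\pm f)$ lies on the half-lines $(x\pm t\theta,\theta)$, $t>0$, with $(x,\theta)\in\WF(f)$ and $|\theta|=1$. If $|\pd^\alpha V|\le C_\alpha k^{1+|\alpha|/3}$, then $T_V\F f$ is microlocalized at the points $(y,\theta_{\tan})$ with $y\in x+\R\theta$ for such an $(x,\theta)$. Here $\theta_{\tan}$ is the tangential component. Away from the support of a density $\psi$ of this kind, $\WF(\SL\psi)$ lies on the half-lines $(y+t\theta,\theta)$, $t>0$, with $(y,\theta_{\tan})\in\WF(\psi)$. All three statements follow from nonstationary phase.

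\item[(F3)] \emph{Convex obstacles} \cite[\S9]{MT}. If the boundary has positive curvature, the current due to $e^{ik\theta\cdot x}$ is $V_0(y,\theta)e^{ik\theta\cdot y}$, with $|\pd_{y,\theta}^\alpha V_0|\le C_\alpha k^{1+|\alpha|/3}$. Near the curve $\nu\cdot\theta=0$ there is a complete asymptotic expansion
\[
V_0\sim\sum_{p,q\ge0}k^{2/3-2p/3-q}\,b_{pq}(y,\theta)\,\Psi^{(p)}\big(k^{1/3}Z(y,\theta)\big).
\]
Here $b_{pq}$ and $Z$ are smooth, $Z$ is real and vanishes exactly to first order on that curve, and $|\Psi^{(p)}(t)|\le C_p(1+|t|)^{1-p}$.
\end{itemize}
In (F3) we can write $Z=e(y,\theta)\,\nu\cdot\theta$ with $e$ smooth and nonzero. Replacing $\nu\cdot\theta$ by $z$ in a partial sum gives (\ref{eq:adm}). So $V_0$, cut off near a point of the curve $\nu\cdot\theta=0$, is admissible.

\subsection{Wave packets: one contact with the boundary}

The next lemma carries a packet past one contact. Its outcome has the same form for a reflection and for a grazing contact.

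\begin{lemma}\label{teo:step}
Let the ray from $\rho=(x_0,\theta_0)\in\Omega\times S^1$ first meet $\Gamma$ at $y_0$, either transversally or tangentially at a strictly convex point. Let $\rho'=(x_0',\theta_0')$ be a point of the ray sufficiently shortly after $y_0$, and let $U'$ be a neighborhood of $\rho'$. There exist a neighborhood $U$ of $\rho$ and an admissible $V$ such that, for every packet $f$ in $U$, there is a packet $f'$ in $U'$ with
\begin{equation}\label{eq:step}
\pd_\nu Rf\equiv T_V\F f+\pd_\nu Rf',\qquad \F f'\equiv(I-\F T_V)\F f .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to construct $f'$ and a function $v$ on $\overline\Omega$, of fixed compact support, such that
\begin{equation}\label{eq:local}
-Pv\equiv f-f',\qquad v|_\Gamma\equiv0,\qquad \pd_\nu v\equiv T_V\F f .
\end{equation}
Indeed, (F1) then gives $Rf\equiv v+Rf'$, which implies the first identity. Green's formula for $v$ and $e^{-ik\theta\cdot x}$ gives the second.

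The set $U$ is chosen last, so small that the lines in (F2) stay as close to the central ray as we need. Let $b(\theta)$ be a cutoff of small support equal to one near $\theta_0$, so that $b\F f\equiv\F f$.

\emph{Transversal contact.} On a small disc $B$ around $y_0$, and for $\theta\in\supp b$, the WKB construction gives a reflected wave $r_\theta=a(x,\theta)e^{ik\phi(x,\theta)}$. Here $a$ is a classical symbol of order zero, $Pr_\theta\equiv0$, and $r_\theta=e^{ik\theta\cdot x}$ on $\Gamma\cap B$, where $\nabla\phi$ is the mirror image of $\theta$. We require $x_0'\in B$. Put
\[
r=\int b(\theta)\,r_\theta\,\F f(\theta)\,d\theta .
\]
If the reflected line through $x$ meets $\Gamma$ at $y$, then $\pd_\theta\phi(x,\theta)=\pd_\theta(\theta\cdot y)$ with $y$ held fixed. By nonstationary phase, $\WF(r)$ therefore lies on the reflections of the lines through $\WF(f)$. By (F2), $R^-f$ is negligible on $B$. Hence (\ref{eq:herglotz}) shows that $R^+f\equiv r$ on $\Gamma\cap B$.

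Choose a cutoff $\chi_1$ equal to one near the segment $[x_0,y_0]$. We require that its support meet $\Gamma$ only in $B$, and meet the continuation of the segment beyond $y_0$ only inside $D$. Choose $\chi_2\in C_c^\infty(B)$ equal to one near $y_0$, such that the reflected half-line meets $\supp\nabla\chi_2$ only at points $x$ with $(x,\theta_0')\in U'$. Let
\[
v=\chi_1R^+f-\chi_2r .
\]
On $\overline\Omega$, the term $[\Delta,\chi_1]R^+f$ is negligible, and $-[\Delta,\chi_2]r$ agrees with a packet $f'$ in $U'$ up to a negligible term. Near $\Gamma$, both terms of $v$ are negligible except close to $y_0$, where both cutoffs equal one. Thus (\ref{eq:local}) holds with
\[
V(y,\theta)=\chi_2(y)\,b(\theta)\,e^{-ik\theta\cdot y}\,\pd_\nu\big(e^{ik\theta\cdot y}-r_\theta\big).
\]
All derivatives of $V$ are $O(k)$, so it is admissible.

\emph{Tangential contact.} Complete a short arc of $\Gamma$ around $y_0$ to a closed curve $\Gamma_0$ of positive curvature, bounding an obstacle $D_0$. The line $x_0+\R\theta_0$ meets $\overline{D_0}$ only at $y_0$. Let $u_\theta$ be the total field for $D_0$ and the direction $\theta$, and let $V_0$ be as in (F3). Put $\psi_0=T_{V_0}\F f$ on $\Gamma_0$, and let $\SL_0$ be the single layer potential of $\Gamma_0$. By (\ref{eq:herglotz}), outside $D_0$,
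\[
w:=R^+f-\SL_0\psi_0=R^-f+\int u_\theta\,\F f(\theta)\,d\theta .
\]
Since $R^-f$ is negligible near $\overline{D_0}$, the last expression shows that $w\equiv0$ and $\pd_\nu w\equiv\psi_0$ on $\Gamma_0$.

By (F2), $\psi_0$ is microlocalized near $(y_0,\theta_0)$. A unit vector at a point near $y_0$ whose tangential component is close to $\theta_0$ is itself close to $\theta_0$. Apply (F2) to the first expression for $w$, after cutting off $\psi_0$ near $y_0$. Away from $x_0$ and $y_0$, and in a bounded region, $\WF(w)$ lies close to the half-line $\{(x_0+t\theta_0,\theta_0):t\ge0\}$. Away from this half-line, $w$ is negligible up to the boundary.

Choose $\chi_3$ equal to one near $[x_0,y_0]$ and supported in a thin neighborhood of $[x_0,x_0']$, in which $D$ and $D_0$ coincide. We require that the half-line meet $\supp\nabla\chi_3$ only at points $x$ with $(x,\theta_0)\in U'$. Then $[\Delta,\chi_3]w$ agrees with a packet $f'$ in $U'$ up to a negligible term. So (\ref{eq:local}) holds with $v=\chi_3w$ and $V=\chi_3bV_0$, which is admissible.
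\end{proof}

\subsection{Wave packets: summation along rays}

Fix an explicit radial cutoff $\chi$ equal to one on an open disc containing $\overline D$, and supported in a square $Q$. Put
\[
f_\omega=-[\Delta,\chi]e^{ik\omega\cdot x}.
\]
Then $Rf_\omega=u-(1-\chi)u^{inc}$, so that $\psi=\pd_\nu Rf_\omega$. For an explicit function $\beta(x,\omega)$ on $Q\times S^1$, define
\[
\psi_\beta(\cdot,\omega)=\pd_\nu R(\beta f_\omega).
\]
By Green's representation formula, (F1) and elliptic regularity,
\begin{equation}\label{eq:psibeta}
A\psi_\beta=g_\beta:=(\pd_\nu-ik)R^+(\beta f_\omega),\qquad |\pd^\alpha_{y,\omega}\psi_\beta|\le C_\alpha k^{3+|\alpha|}.
\end{equation}
We call $\beta$ \emph{adapted} if every $(x,\omega)\in\supp\beta$ with $x\in\supp\nabla\chi$ is regular.

\begin{lemma}\label{teo:structure}
Let $\beta$ be adapted. There is an integer $m$ such that, up to $O(k^{-\infty})$ uniformly on $\Gamma\times S^1$, the function $\psi_\beta$ is a fixed finite sum of terms
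\begin{equation}\label{eq:word}
T_{V_j}\F\,T_{V_{j-1}}\F\cdots T_{V_1}\F\big(a(\cdot,\omega)\,e^{ik\omega\cdot(\cdot)}\big),\qquad 1\le j\le m .
\end{equation}
The $V_i$ are admissible, and $a$ is a smooth function on $Q\times S^1$ all of whose derivatives are $O(k)$.
\end{lemma}

\begin{proof}
Let $\rho_0$ be regular, with $n$ contacts. Choose $\rho_i$ on its ray shortly after the $i$-th contact. The half-line from $\rho_n$ misses $\overline D$. By (F2) and (F1), $\pd_\nu Rf\equiv0$ for every packet $f$ in a small neighborhood $U_n$ of $\rho_n$.

Going backwards, Lemma \ref{teo:step} provides neighborhoods $U_{n-1},\dots,U_0$ and amplitudes $V_n,\dots,V_1$. Iterating (\ref{eq:step}) gives, for every packet $f$ in $U_0$,
\[
\pd_\nu Rf\equiv\sum_{i=1}^nT_{V_i}(I-\F T_{V_{i-1}})\cdots(I-\F T_{V_1})\F f .
\]
Negligible errors stay negligible, since all the operators are polynomially bounded.

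Cover the compact set $\supp\beta\cap(\supp\nabla\chi\times S^1)$ by finitely many such $U_0$, and take a subordinate partition of unity $\zeta(x,\omega)$. For any choice of $\omega=\omega(k)$, the function $\zeta\beta f_\omega$ is a packet in the corresponding $U_0$. Since $\omega(k)$ is arbitrary, the errors are uniform in $\omega$. Expanding the products gives the result.
\end{proof}

Written out, (\ref{eq:word}) is an integral with phase $k\big(\omega\cdot y_0+\sum_{i=1}^j\theta_i\cdot(y_i-y_{i-1})\big)$, where $y_0\in Q$, $y_i\in\Gamma$ for $i\ge1$, and $y_j=y$. All the information about rays, shadows and diffraction is in the amplitudes.

\subsection{The algorithm}\label{sec:algo}

We now prove that \emph{$\psi_\beta$ is compressible when $\beta$ is adapted}. Fix $N$ and $\delta\le1$, and put
\[
N_1=2N+5,\qquad \delta_0=\frac{\delta}{12(m+1)},\qquad h=1/\lceil M^{\delta_0}\rceil .
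\]
The polynomial degree $r$ will be fixed below.

\begin{itemize}
\item \emph{Trial space.} On $\Gamma\times S^1$ and on $Q\times S^1$, take the nodal bases $p_\mu$ of piecewise tensor-product polynomials of degree $r$, on uniform grids of step $h$. On $[-1,1]$, take the nodal basis $q_l$ of continuous piecewise polynomials of degree $r$, on a mesh whose cell at $z$ has length comparable to $h(k^{-1/3}+|z|)$. This mesh has $O(h^{-1}\log M)$ cells.

Let $b_1,\dots,b_L$ be the following functions on $\Gamma\times S^1$. First, take all the expressions (\ref{eq:word}) in which $a$ is some $p_\mu$ and each $V_i$ is of the form $p_\mu(y,\theta)\,q_l(\nu(y)\cdot\theta)$. Second, take the functions $p_\mu(y,\omega)$ themselves.

Then $L=O(h^{-4m-3})$ and $|b_j|=O(1)$. By Lemmas \ref{teo:int} and \ref{teo:rules}, the $b_j$ form a compressible family indexed by $j$. So do the $Ab_j$, and $g_\beta$ is compressible.

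\item \emph{Approximation.} We claim that, for $r$ large, there is a vector $c^*$ with
\begin{equation}\label{eq:approx}
\Big\|\psi_\beta-\sum_jc_j^*b_j\Big\|_\infty=O(M^{-N_1}),\qquad |c^*|=O(M^{m+4}).
\end{equation}
Suppose first that $k\ge M^{\delta_0/2}$. The error in Lemma \ref{teo:structure} is then $O(M^{-\infty})$, and the error in (\ref{eq:adm}) can be made smaller than any fixed power of $M$. Interpolate each $a$ and each $V_i^\sharp$ in the bases above. The coefficients are $O(k)$ and the errors are $O(kh^{r+1})$. As (\ref{eq:word}) is multilinear in at most $m+1$ amplitudes, we obtain coefficients $O(k^{m+1})$ and an error $O(k^{m+1}h^{r+1})$.

If $k<M^{\delta_0/2}$, interpolate $\psi_\beta$ directly by the $p_\mu$. By (\ref{eq:psibeta}), the coefficients are $O(k^3)$ and the error is $O(k^3(kh)^{r+1})$, with $kh\le M^{-\delta_0/2}$. In both cases a large $r$ gives (\ref{eq:approx}).

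\item \emph{Least squares.} With $\tau=M^{-N_1-m-4}$, let $c$ minimize
\[
\mathcal J(c)=\Big\|\sum_jc_jAb_j-g_\beta\Big\|^2_{L^2(\Gamma\times S^1)}+\tau^2|c|^2 .
\]
The norm of $A$ on $L^\infty$ is $O(k)$, so $\mathcal J(c)\le\mathcal J(c^*)=O(M^{2-2N_1})$. By (F1),
\begin{equation}\label{eq:L2}
\Big\|\psi_\beta-\sum_jc_jb_j\Big\|_{L^2}=O(M^{1-N_1}),\qquad |c|=O(M^{m+5}).
\end{equation}
The normal equations involve the numbers $\langle Ab_i,Ab_j\rangle$ and $\langle g_\beta,Ab_j\rangle$. By Lemma \ref{teo:int}, each can be computed to any fixed polynomial accuracy in $O(M^{\delta_0})$ operations. The matrix is Hermitian and at least $\tau^2I$, and all entries are polynomially bounded. Hence a sufficiently high polynomial accuracy changes $c$ by $O(M^{-N_1-1})$, which preserves (\ref{eq:L2}). Assembly and Cholesky factorization cost $O(L^2M^{\delta_0}+L^3)=O(M^\delta)$.

\item \emph{Pointwise accuracy.} Let $\eta=M^{-N-4}$. In the periodic coordinates $t$ of $\Gamma\times S^1$, put $b_j^\eta(t)=\int_{[0,1]^2}b_j(t+\eta t')\,dt'$. The $b_j^\eta$ are compressible by Lemma \ref{teo:int}. The Lipschitz constant of $\psi_\beta$ is $O(k^4)$, so (\ref{eq:L2}) and the Cauchy--Schwarz inequality give
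\[
\Big\|\psi_\beta-\sum_jc_jb_j^\eta\Big\|_\infty=O\big(k^4\eta+\eta^{-1}M^{1-N_1}\big)=O(M^{-N}).
\]
Replace each $b_j^\eta$ by a chirp sum of accuracy $O(M^{-N-m-6})$, at cost $O(M^{\delta_0})$, and output the linear combination.
\end{itemize}

This proves that $\psi_\beta$ is compressible. By Lemmas \ref{teo:int} and \ref{teo:rules}, so are $\F\psi_\beta$ and $\SL\psi_\beta$.

\begin{proof}[Proof of Theorem \ref{teo:main}]
Take $\beta=\beta(\omega)$ equal to one on $W$ and zero near $E$. If $x\in\supp\nabla\chi$, the ray from $(x,\omega)$ either misses $\overline D$ or is part of a ray that comes from infinity with direction $\omega$. Hence $\beta$ is adapted. For $\omega\in W$ we have $\psi_\beta=\psi$. Take $N=1$ and $M=C_0k/\eps$ with $C_0$ large.
\end{proof}

Apart from the parametrization of $\Gamma$, the algorithm uses only the cutoffs $\chi,\beta$ and finitely many constants, such as $m$, that do not depend on $k$ or $\eps$.

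\subsection{Proof of Corollary \ref{teo:cor}}

Let $\Pi$ be the compact set of pairs. The incoming part of the $i$-th singular ray crosses $\supp\nabla\chi\times S^1$ in a compact set. Let $\beta_i(x,\omega)$ be explicit, equal to one near that set, and supported in a small neighborhood of it. The supports are disjoint, and $\beta=1-\sum_i\beta_i$ is adapted. Therefore $\F\psi_\beta$ is compressible.

It remains to treat $w_i=R(\beta_if_\omega)$. Let $\tilde\chi$ be a radial cutoff equal to one on a disc containing $Q$. Green's formula for $\tilde\chi w_i$ gives
\[
\F(\pd_\nu w_i)=\F(\beta_if_\omega)-\F([\Delta,\tilde\chi]w_i).
\]
The first term on the right is compressible.

For the second we use propagation of singularities: away from the source, the wavefront set of the outgoing solution $Rf$ lies on the generalized rays issued forward from $\WF(f)$. This is the theorem of \cite{MS}; see \cite[\S13.3]{GRS} for its semiclassical form. By continuity, the rays from $\supp\beta_i$ cross $\supp\nabla\tilde\chi$ with directions close to $\theta_i$. So the second term is $O(k^{-\infty})$ unless $\theta$ is close to $\theta_i$, and it vanishes unless $\omega$ is close to $\omega_i$. If the supports of the $\beta_i$ are small enough, it is $O(k^{-\infty})$ uniformly on $\Pi$.

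This error is $O(M^{-\infty})$ when $k\ge M^{\delta_0/2}$. When $k<M^{\delta_0/2}$, run the algorithm with $\beta=1$ instead; in that range the proof of (\ref{eq:approx}) did not require $\beta$ to be adapted. \qed

%-----------------------------------------------------------------------
\section{Exceptional directions}\label{sec:lower}

We now work under the hypothesis of Theorem \ref{teo:lower}. The singular ray reaches the inflection point along its convex side, and a concave arc lies ahead. Let $\sigma>0$ be arclength on this arc, measured from the inflection, and let $\kappa(\sigma)>0$ be the absolute value of the curvature. For small $\sigma$ we have $\kappa\asymp\sigma$ and $\kappa'\asymp1$. We may assume that the parameter $s$ increases with $\sigma$.

The idea is that every point of the arc is reached by rays of the plane wave after arbitrarily many reflections. Each such ray contributes its own local frequency, whereas a chirp has only one.

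\subsection{Rays in the whispering gallery}

\begin{lemma}\label{teo:rays}
There exist $\sigma^*,n_0,C>0$ with the following property. For every $\sigma\in[\sigma^*/2,\sigma^*)$ and $n\ge n_0$, there is a ray of incoming direction $\omega$ whose first $n$ contacts are reflections at points $0<\sigma_1<\dots<\sigma_n=\sigma$. If $\vt_j$ is its angle with $\Gamma$ at $\sigma_j$, then, uniformly in $\sigma$:
\begin{itemize}
\item[(a)] $\sigma_1$, $\sigma_{j+1}-\sigma_j$ and $\vt_j$ are all at least $n^{-C}$;
\item[(b)] $1/\vt_n=\gamma(\sigma)\,(n+O(\log n))$, where $\gamma(\sigma)\asymp1$;
\item[(c)] in a bounded region and up to the $n$-th contact, the linearized flow between any two points of the ray has norm $O(n^C)$.
\end{itemize}
\end{lemma}

These rays are visible in the exact solution as long as $n$ is at most a small power of $k$.

\begin{lemma}\label{teo:beam}
For a ray as in Lemma \ref{teo:rays}, let $\x(s_0)$ be the $n$-th contact, and put
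\[
\xi_n=|\dot\x(s_0)|\cos\vt_n,\qquad \vf_n(\x(s))=e^{-ik\xi_n(s-s_0)-k(s-s_0)^2/2},\quad |s-s_0|\le\tfrac12 .
\]
There is $c_0>0$ such that, for all large $k$ and all such rays with $n\le k^{c_0}$,
\[
\Big|\int_\Gamma\psi(y,\omega)\,\vf_n(y)\,dy\Big|\ge1 .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{teo:lower}}

Let $c_1=\min(c_0/2,1/30)$ and $c=c_1/2$. Suppose that $\tilde\psi$ has $K<k^c$ terms. Put $v_0=\max|\dot\x|$ and fix an integer $r\ge5C+5$.

Consider one term $ae^{i\phi}$. Split $[0,1]$ into a bounded number of intervals on which $\phi$ is $C^1$ and either $|\phi'|\le2v_0k$ or $|\phi'|>2v_0k$. Put $g=\phi'/k$ in the first case and $g=k/\phi'$ in the second, so that $g$ is bounded. Split further by applying Lemma \ref{teo:deriv} to $a$ and $g$.

All the terms together produce $O(K)$ endpoints. We can therefore choose $s_0$, corresponding to some $\sigma\in[\sigma^*/2,\sigma^*)$, at distance $\gtrsim1/K$ from all of them. On the window $|s-s_0|\le k^{-2/5}$, every term satisfies
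\[
|a^{(l)}|\lesssim k^CK^l,\qquad |g^{(l)}|\lesssim K^l,\qquad l\le r .
\]
The functions $\vf_n$ are $O(k^{-\infty})$ outside this window. Inside it, each derivative of their Gaussian factor costs at most $k^{3/5}$.

In the first case, if $|\xi_n-g(s_0)|\ge k^{-1/5}$, then $|\phi'-k\xi_n|\gtrsim k^{4/5}$ on the window. In the second case, $(\phi'-k\xi_n)^{-1}=k^{-1}g/(1-\xi_ng)$ with $|\xi_ng|\le1/2$. In either situation each integration by parts gains $k^{-1/5}$, and
\begin{equation}\label{eq:small}
\int_\Gamma ae^{i\phi}\vf_n\,dy=O(k^{C-r/5})=O(1/k).
\end{equation}

Now take $n=l^2$ with $l_0\le l\le k^{c_1}$, where $l_0$ is a large constant. By Lemma \ref{teo:rays}(b), the corresponding $\xi_n$ are separated by $\gtrsim k^{-5c_1}\ge k^{-1/6}$. Each term of $\tilde\psi$ can therefore violate (\ref{eq:small}) for at most one of them. There are more than $K$ of them, so for some $n$ we have $\int\tilde\psi\vf_n=O(K/k)$. Also $\int(\psi-\tilde\psi)\vf_n=O(k^{-1/2})$. For large $k$ this contradicts Lemma \ref{teo:beam}. \qed

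%-----------------------------------------------------------------------
\appendix
\section{Additional proofs}

{\bf Proof of Lemma \ref{teo:deriv}.}

We may treat the real and imaginary parts separately. By cell decomposition \cite{vdD}, there is a splitting of the stated kind such that, on each $I$, the function $g$ is $C^{r+1}$ and none of $g',\dots,g^{(r+1)}$ changes sign. Then $|g^{(l)}|$ is monotone on $I$ for $1\le l\le r$.

Let $d=\operatorname{dist}(t,\pd I)$. On an interval of length $d$ on one side of $t$, we have $|g^{(l)}|\ge|g^{(l)}(t)|$. The $l$-th finite difference with step $d/(l+1)$ on that interval is thus at least $(d/(l+1))^l|g^{(l)}(t)|$ in modulus. It is also at most $2^l\sup_I|g|$.

\bigskip
{\bf Proof of Lemma \ref{teo:int}.}

Assume $\delta\le1$. Approximate $f$ within $O(M^{-N})$ by a $B$-bounded chirp sum of $O(M^{\delta/2})$ terms, where $B=M^{C'}$. Put $\eta=B^{-2}M^{-N-1}$. It suffices to approximate the integral of one term $ae^{i\phi}$ within $O(B^2\eta)$, by $O(M^{\delta/2})$ chirps. All the objects below are semialgebraic in $(x,\lambda,\eta)$.

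Split the $y$-interval into a bounded number of pieces on which $\phi$ is $C^1$ in $y$ and either $|\phi_y|\le\eta$ or $|\phi_y|>\eta$. On a piece of the first kind, freeze $e^{i\phi}$ at the midpoint, with error $O(B\eta)$. On a piece of the second kind, use $t=\phi$ as the variable of integration. We are left with integrals
\[
\int_Ig(t)\,dt\quad\text{or}\quad\int_Ig(t)e^{it}\,dt,\qquad |g|\le B/\eta,\quad |I|\le2B .
\]
Subdivide so that Lemma \ref{teo:deriv} holds on $I$, with an order $r$ fixed below. Discard $I$ if $|I|<\eta^2$. Otherwise discard a portion of length $\eta^2|I|$ at each end. The error is $O(B^2\eta)$.

Divide the rest into cells whose length is at most $h=M^{-\delta/4}$ times their distance to $\pd I$. There are $O(h^{-1}\log M)$ cells, and their relative positions in $I$ can be taken independent of $x$ and $\lambda$. On each cell replace $g$ by its Taylor polynomial $p$ of degree $r-1$ at the left endpoint. The total error is $O(B^2\eta^{-1}h^r)$, and we choose $r$ so that $h^r\le\eta^2$.

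The remaining integrals are elementary, since
\[
\int p(t)e^{it}\,dt=e^{it}\sum_{l<r}i^{\,l-1}p^{(l)}(t).
\]
Each cell thus contributes at most two chirps. Their amplitudes and phases are fixed semialgebraic functions of $x$, $\lambda$, $\eta$ and the relative positions of the cell's endpoints. The phases are at most $B$, and the amplitudes are $O(B\eta^{-1-4r})$ by Lemma \ref{teo:deriv}. Finitely many templates can be merged into one by adding a discrete parameter.

The new template depends only on the old one and on $r$. At run time, the algorithm merely appends $\eta$ and the relative positions to each $\lambda_j$.

\bigskip
{\bf Proof of Lemma \ref{teo:rules}.}

Part (a) is immediate, since the families are polynomially bounded. For (b), replace $f$ by Taylor polynomials of high fixed degree on a grid of step $M^{-\delta/d}$. For (c), approximate $X$ in this way, project the result onto the box, and substitute it into a chirp sum for $f$.

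For (d), recall that $|G(x)|\le C(1+|\log k|x||)$, and that $|\pd_{\nu_x}G(x-y)|\le Ck^{1/2}$ on $\Gamma\times\Gamma$. Let $\eta$ be a large negative power of $M$, and multiply the kernels by $\min(1,(|x-y|/\eta-1)_+)$. This changes the operators by $O(k\eta^{1/2})$ in the supremum norm. The truncated $G$ and $\nabla G$ have Lipschitz constants polynomial in $M$.

They are also compressible. Indeed, for $j=0,1$, Hankel's formula \cite[\S6.12]{Wat} reads
\[
H_j^{(1)}(z)=C_j\,z^{-1/2}e^{iz}\int_0^\infty e^{-t^2}t^{2j}\Big(1+\frac{it^2}{2z}\Big)^{j-1/2}dt .
\]
Truncate the integral at a multiple of $\log M$ and replace $e^{-t^2}$ by piecewise Taylor polynomials. With $z=k|x|$ and $|x|\ge\eta$, the other factors form a single polynomially bounded chirp, so Lemma \ref{teo:int} applies. Now use (a), (b), (c) and Lemma \ref{teo:int} once more.

\bigskip
{\bf Proof of Lemma \ref{teo:rays}.}

Consider the chord from $\sigma$ to $\sigma'=\sigma+\ell$, making angles $\vt,\vt'$ with the arc. If $\alpha$ is the tangent angle and $\bar\alpha$ the angle of the chord, then $\int_\sigma^{\sigma'}\sin(\alpha-\bar\alpha)=0$. So $\bar\alpha$ is the mean of $\alpha$ up to $O(\ell^3)$, and
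\begin{equation}\label{eq:chord}
\vt=\frac\ell2\kappa(\sigma)+\frac{\ell^2}6\kappa'(\sigma)+O(\ell^3),\qquad
\vt'=\frac\ell2\kappa(\sigma')-\frac{\ell^2}6\kappa'(\sigma')+O(\ell^3).
\end{equation}
The chord has length $\ell+O(\ell^3)$. Since $\kappa'\asymp1$, on a short enough arc we obtain
\begin{equation}\label{eq:mono}
\vt'/\kappa(\sigma')\le\ell/2\le\vt/\kappa(\sigma).
\end{equation}

\emph{Existence.} For each small $\sigma_1>0$, the ray of direction $\omega$ aimed at $\sigma_1$ has no earlier contact, and $\vt_1=\int_0^{\sigma_1}\kappa\asymp\sigma_1^2$. Put $\ell_j=\sigma_{j+1}-\sigma_j$ and $\kappa_j=\kappa(\sigma_j)$. By (\ref{eq:mono}), the next contact lies on the arc as long as $\sigma_j\le\sigma^*$, if $\sigma^*$ is small, and
\[
\ell_j\le\ell_{j-1}\le\dots\le\ell_1\le C\sigma_1 .
\]
Consequently $\ell_j/\sigma_j\le C/j$ and $\sigma_n\le Cn\sigma_1$. Consider $\min(\sigma_n,\sigma^*)$, set equal to $\sigma^*$ if the ray passes $\sigma^*$ earlier. It is a continuous function of $\sigma_1\in(0,\sigma^*]$ that tends to zero with $\sigma_1$ and equals $\sigma^*$ at $\sigma_1=\sigma^*$. It therefore takes the value $\sigma$.

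\emph{Parts (a) and (b).} By (\ref{eq:chord}), both $\vt_{j+1}/\vt_j$ and $(\kappa_{j+1}/\kappa_j)^{1/3}$ are comparable to one, and both equal
\[
1+\frac{\ell_j\kappa'(\sigma_j)}{3\kappa_j}+O(\ell_j^2/\sigma_j^2).
\]
So $I_j=\vt_j\kappa_j^{-1/3}$ satisfies $|\log(I_{j+1}/I_j)|\le Cj^{-2}$. It follows that $I_j=I_n(1+O(1/j))$ and $I_j\asymp I_1\asymp\sigma_1^{5/3}$.

Let $\Lambda(\sigma)=\int_0^\sigma\kappa^{2/3}$. Then $\Lambda(\sigma_1)=O(I_1)$, and (\ref{eq:chord}) gives $\Lambda(\sigma_{j+1})-\Lambda(\sigma_j)=2I_j(1+O(1/j))$. Summing,
\[
\Lambda(\sigma)=2I_n\,(n+O(\log n)),
\]
which is (b). Hence $I_j\asymp1/n$ and $\sigma_1\asymp n^{-3/5}$. Since $\vt_j=I_j\kappa_j^{1/3}$ and $\ell_j\asymp\vt_j/\sigma_j$, part (a) follows.

\emph{Part (c).} The linearized flow acts on $(J,J')$, where $J$ is the transverse displacement of a neighboring ray. With the usual orientation, $J$ is continuous, is affine on each segment, and its slope jumps by $-2\kappa_jJ/\sin\vt_j$ at the $j$-th reflection. Let $L_j$ be the chord lengths, and let $X_j$ be $(-1)^j$ times the value of $J$ at the $j$-th contact. Then
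\[
\frac{X_{j+1}-X_j}{L_j}-\frac{X_j-X_{j-1}}{L_{j-1}}=q_jX_j,\qquad q_j=\frac{2\kappa_j}{\sin\vt_j}-\frac2{L_j}-\frac2{L_{j-1}} .
\]
The two expansions (\ref{eq:chord}) of $\vt_j$ show that $\vt_j\asymp\ell_j\sigma_j\asymp\ell_{j-1}\sigma_j$ and $\ell_{j-1}-\ell_j=O(\ell_j^2/\sigma_j)$. They also give
\[
\frac2{\ell_j}+\frac2{\ell_{j-1}}=\frac{2\kappa_j}{\vt_j}+\frac{(\ell_j-\ell_{j-1})\kappa'(\sigma_j)}{3\vt_j}+O\Big(\frac{\ell_j^2}{\vt_j}\Big).
\]
Therefore $q_j=O(\ell_j/\sigma_j^2)$. In the variables $X_j$ and $\sigma_j(X_{j+1}-X_j)/L_j$, one step of the recursion and its inverse are both of the form $I+O(1/j)$. Any product of consecutive steps is thus $O(n^C)$. By (a), returning to $(J,J')$ and including the first and last reflections costs another power of $n$.

\bigskip
{\bf Proof of Lemma \ref{teo:beam}.}

We send a Gaussian beam \cite{Ral} backwards along the ray, starting from $\x(s_0)$. Let $t$ be the distance traveled and $z$ the transverse coordinate. On each segment the beam is
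\[
v=e^{ik\Phi}\sum_{l,p\ge0}k^{-l}a_{lp}(t)z^p,\qquad \Phi=t+\sum_{p\ge2}\Phi_p(t)z^p,
\]
with finite sums. The eikonal and transport equations are imposed to high order at $z=0$. On $\Gamma$ we require, to high order, that $v=\vf_n$ at $\x(s_0)$ and that consecutive beams cancel at the reflection points. Fix the orders so that, for fixed $n$, the errors are $O(k^{-4})$. We need to track their dependence on $n$. Below, $C$ depends on these orders but not on $n$ or $k$.

\emph{Leading coefficients.} We have $2\Phi_2=J'/J$ and $a_{00}=\pm J^{-1/2}$, where $J$ is a complex solution of the linearized flow. The boundary value $\vf_n$ gives
\[
J(0)=1,\qquad \operatorname{Im}J'(0)=(|\dot\x(s_0)|\sin\vt_n)^{-2}\gtrsim1,\qquad |J'(0)|=O(n^C).
\]
By Lemma \ref{teo:rays}(c), $|J|+|J'|=O(n^C)$. The Wronskian $\operatorname{Im}(\overline JJ')$ is conserved, so $|J|$, $|J'|$ and $\operatorname{Im}\Phi_2$ are $\gtrsim n^{-C}$.

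\emph{Other coefficients.} Order them as $\Phi_3,\Phi_4,\dots$, then $a_{0p}$ by increasing $p$, then $a_{1p}$, and so on. Along a segment, the eikonal and transport equations take the form
\[
\Phi_p'+p\frac{J'}J\Phi_p=\cdots,\qquad a_{lp}'+\Big(p+\frac12\Big)\frac{J'}Ja_{lp}=\cdots,
\]
where the right sides are polynomials in $J'/J$ and the earlier coefficients. So the derivatives of $J^p\Phi_p$ and $J^{p+1/2}a_{lp}$ involve only $J^{\pm1/2}$, $J'$ and earlier coefficients.

At the $j$-th reflection, $z$ equals $\pm\sin\vt_j$ times arclength on $\Gamma$, to first order. Match the Taylor coefficients of order $p$ along $\Gamma$. The quantities $J^p\Phi_p$ and $J^{p+1/2}a_{lp}$ are then multiplied by a constant of modulus one, and shifted by a polynomial in $J^{\pm1/2}$, $J'$ and earlier coefficients. The coefficients of this polynomial are bounded by a power of $1/\sin\vt_j$.

There are fewer than $n$ reflections and the total length is bounded. By induction along the ordering, all coefficients and their derivatives are $O(n^C)$.

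\emph{Cutoffs.} Extend each segment slightly into $D$, and restrict its beam to a tube of radius $n^{-C'}$, with $C'$ large. In the tube, $\operatorname{Im}\Phi\gtrsim n^{-C}z^2$. By Lemma \ref{teo:rays}(a), the tube meets $\Gamma$ only near the reflection points at its ends. This includes the last segment, which clears the convex side by $\gtrsim\sigma_1^3$. If $n\le k^{c_0}$ with $c_0$ small, the cutoffs cause negligible errors. The sum $v$ of the beams then satisfies
\[
Pv=O(n^Ck^{-4})\ \text{ in }\Omega\cap Q,\qquad v-\vf_n=O(n^Ck^{-4})\ \text{ on }\Gamma .
\]

\emph{Reciprocity.} Put $f=[\Delta,\chi]v$. Both $u$ and $\psi$ are $O(k^3)$, so Green's formula for $u$ and $\chi v$ gives
\[
\int_\Gamma\psi\vf_n\,dy=\int uf\,dx+O(n^C/k).
\]
The function $f$ is a packet moving in the direction $-\omega$, away from $D$. By (F2), $R^+f$ is negligible near $\Gamma$. Hence $\int(\SL\psi)f=\int_\Gamma\psi\,R^+f$ is negligible, and we may replace $u$ by $e^{ik\omega\cdot x}$.

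On the last segment $\omega\cdot x+t$ is constant, and so is $J'$. The leading part of $f$ is $2ik\,\pd_t\chi\,a_{00}\,e^{ik(t+\Phi_2z^2)}$. Evaluating the Gaussian integral in $z$ and using $\int\pd_t\chi\,dt=-1$, we find
\[
\Big|\int e^{ik\omega\cdot x}f\,dx\Big|=2\sqrt{2\pi k}\;|J'|^{-1/2}+O(n^C).
\]
Since $|J'|=O(n^C)$, this exceeds $2$ when $c_0$ is small and $k$ is large. The lemma follows.

\end{document}
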